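# Simultaneous prime values of linear forms on thin orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any $k$ pairwise independent linear forms with no local obstruction are simultaneously prime on a Zariski dense subset of any orbit of a subsemigroup of $\mathrm{SL}_2(\mathbb Z)$ whose growth exponent exceeds a constant $\delta_k<1$. In particular, the saturation number for areas in such thin orbits of Pythagorean triples is exactly 4, as conjectured. The best previous bound was 18. The proof combines the dispersion argument of Bourgain and Kontorovich with a new polynomial bound for Gowers norms of Type I and Type II sums.

## 1. Introduction

### The problem and earlier results

Let $\Gamma\subset \mathrm{SL}_2(\mathbb Z)$ be a semigroup. Using the operator norm, put
$$\delta(\Gamma)=\liminf_{T\to\infty}\frac{\log\#\{\gamma\in\Gamma:\|\gamma\|\le T\}}{2\log T}.$$
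For a finitely generated non-elementary group this is the critical exponent. There are thin (infinite index) groups without parabolic elements whose exponent is arbitrarily close to 1; see [BK10].

Let $v_0\in\mathbb Z^2$ be a primitive row vector, and let $\mathcal O=v_0\Gamma$. A polynomial $F$ that is integer valued on $\mathcal O$ is *primitive* on $\mathcal O$ if for every $q$ it takes a value there coprime to $q$. Its *saturation number* is the least $r$ such that the $v\in\mathcal O$ for which $F(v)$ has at most $r$ prime factors are Zariski dense. Bourgain, Gamburd and Sarnak [BGS] proved that it is finite. Their conjecture predicts that it equals the number of irreducible factors of $F$.

A standard test case, raised by Sarnak, is the normalised area of the Pythagorean triple $(x,y,z)=(d^2-c^2,2cd,c^2+d^2)$:
$$\tfrac1{12}xy=\tfrac16\,cd(d-c)(d+c).$$

* On the full orbit its saturation number is 4, by Green and Tao [GT]. Achenjang and Woo [AW] recently obtained 5 for $xyz/60$, again on the full orbit.
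* On thin orbits with $\delta$ near 1 and no parabolic elements, the successive upper bounds are 40 (Kontorovich–Oh [KO]), 25 (Hong–Kontorovich [HK]) and 18 (Ehrman [E], for $\delta>0.9955$).
* Prime values of a *single* linear form on thin orbits were found by Bourgain and Kontorovich [BK10, BK14]. The recent proofs of Zaremba's conjecture [Sh, Z] also concern a single form.

### New results

**Theorem 1.** *For every $k\ge1$ there is $\delta_k<1$ with the following property. Suppose $\delta=\delta(\Gamma)>\delta_k$. Let $L_1,\dots,L_k\in\mathbb Q[x,y]$ have degree one and pairwise non-proportional linear parts. Suppose each is integer valued on $\mathcal O$, and that their product is primitive on $\mathcal O$. Then the $v\in\mathcal O$ for which $|L_1(v)|,\dots,|L_k(v)|$ are all prime are Zariski dense in the plane.*

*More precisely, for each $\varepsilon>0$ there are arbitrarily large $N$ for which at least $N^{4\delta-2-\varepsilon}$ such $v$ satisfy $|v|\le N$.*

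**Corollary 2.**

(a) *Let $\Gamma$ be a group with $\delta(\Gamma)>\delta_k$. Let $F$ be a product of $k$ rational polynomials of degree one with pairwise non-proportional linear parts. If $F$ is integer valued and primitive on $\mathcal O$, its saturation number is exactly $k$. In particular, if $\delta(\Gamma)>\delta_4$, the area $xy/12$ has saturation number 4 on every orbit where it is primitive, for example the orbit of $(3,4,5)$.*

(b) *There is an absolute constant $A$ such that, for infinitely many pairs of primes $p<q$, all partial quotients of $p/q$ are at most $A$.*

I have not computed $\delta_k$. Nothing is claimed for smaller exponents, or for prime hypotenuses.

### Method

We use the key idea of [BK15]. Write a point of the orbit as $v\omega$, with $v$ a long orbit vector and $\omega\in\Gamma$ short. Apply Cauchy–Schwarz in $v$, and let $v$ run over all lattice points in a box. For us this turns $k$ linear forms on a thin set into $2k$ linear forms on $\mathbb Z^2$, which Gowers norms control.

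The cost is a small power of $N$. The best known bounds for the higher Gowers norms of the primes save only $\exp(-(\log N)^c)$ (Leng [L], using [LSS]; see also [T]). So we need a power saving.

Call a function on $[N]=\{1,\dots,\lfloor N\rfloor\}$ an *atom* if it has the form
$$1_I(n)\sum_{ab=n,\ A/2<a\le A}\alpha(a)\beta(b).$$
Here $I\subset[N]$ is an interval, $|\alpha|,|\beta|\le1$, $1\le A\le N^{3/4}$, and either $\beta\equiv1$ (*type I*) or $A\ge N^{1/10}$ (*type II*). Put $S_g(\theta)=\sum_n g(n)e(\theta n)$.

**Theorem 3.** *For $s\ge2$ there is $c_s>0$ with the following property. Let $M\ge1$, and let $g$ be a linear combination of atoms whose coefficients have absolute sum at most $M$. If $|g|\le M$, then*
$$\|g\|_{U^s[N]}\ll_s M\log N\Big(\frac{1+\|S_g\|_\infty}{N}\Big)^{c_s}.$$

The proof uses no nilsequences. It follows the degree-lowering scheme of Peluse and Prendiville [PP]. The new ingredients are Propositions 7 and 9.

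The next corollary uses the recent theorem [O] that no Dirichlet $L$-function vanishes in $\Re z>7/8$. No other result here depends on that theorem.

**Corollary 4.** *For every $s\ge2$ we have $\|\mu\|_{U^s[N]}\ll N^{-c}$ with $c=c(s)>0$. For every $k\ge3$ there is $c>0$ such that*
$$\sum_{\substack{n,d\in\mathbb Z\\ n,\ n+(k-1)d\in[N]}}\ \prod_{i=0}^{k-1}\Lambda(n+id)=\frac{\mathfrak S_kN^2}{k-1}+O(N^{2-c}),$$
*where $\mathfrak S_k$ is the Hardy–Littlewood singular series.*

## 2. Notation and standard inequalities

Put $\mathbb T=\mathbb R/\mathbb Z$. Let $G=\mathbb Z/P\mathbb Z$, where $P\asymp N$ is a prime with $P\ge10N$. On $G$ write $\hat g(\xi)=\mathbb E_xg(x)e(-\xi x)$ for $\xi\in P^{-1}\mathbb Z/\mathbb Z$. With $\mathcal C$ denoting complex conjugation, put
$$\Delta_hg(x)=\prod_{\sigma\in\{0,1\}^s}\mathcal C^{|\sigma|}g(x+\sigma\cdot h),\qquad \|g\|_{U^s(G)}^{2^s}=\mathbb E_{x\in G,h\in G^s}\Delta_hg(x).$$
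For $g$ on $[N]$, put $\|g\|_{U^s[N]}^{2^s}=N^{-s-1}\sum_{x\in\mathbb Z,h\in\mathbb Z^s}\Delta_hg(x)$. This norm is comparable to $\|g\|_{U^s(G)}$. For $s\ge2$ it is unchanged when $g$ is multiplied by $e(\theta n)$.

We use two standard consequences of Cauchy–Schwarz; see [GT, TV]. If $|b_i|\le1$ and $b_i(u)$ is independent of $u_i$, then
$$\Big|\mathbb E_u\Theta(u)\prod_{i=1}^sb_i(u)\Big|^{2^s}\le\mathbb E_{u^0,u^1}\prod_\sigma\mathcal C^{|\sigma|}\Theta(u^\sigma),\qquad u^\sigma=(u_i^{\sigma_i})_i.\tag{1}$$
If $M_0,\dots,M_s$ are non-constant affine forms on $G^2$, and the linear part of $M_0$ is proportional to none of the others, then
$$\Big|\mathbb E_{x\in G^2}\prod_{i=0}^sF_i(M_i(x))\Big|\le\|F_0\|_{U^s(G)}\prod_{i\ge1}\|F_i\|_\infty.\tag{2}$$

With $c_q$ the Ramanujan sum and $R\le N$, put
$$\Lambda_R(n)=\sum_{q\le R}\frac{\mu(q)}{\varphi(q)}c_q(n)=\sum_{d\mid n}\lambda_d.$$
The $\lambda_d$ are supported on squarefree $d\le R$ and satisfy $|\lambda_d|\le N^{o(1)}$. We have $|\Lambda_R|\le R$ everywhere, and $|\Lambda_R|\le N^{o(1)}$ on $[N]$.

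**Conventions for §§3–5.** The integer $s$ is fixed, $N$ is large, and $\log N\le K\le N^{c}$ with $c=c(s)$ sufficiently small. The letter $C$ denotes constants depending only on $s$ and on the constants $C$ in the hypotheses. *Dense* means of relative density at least $K^{-C}$. Each statement is iterated only $O_s(1)$ times.

## 3. Almost multilinear maps

A function $X_1\times\dots\times X_s\to\mathbb T$ is *degenerate* if it equals $F_1+\dots+F_s$ with $F_i$ independent of the $i$th variable. For $s=0$, only $0$ is degenerate.

A function is *$L$-split* if there is a list of $L$ degenerate functions such that at each point it agrees with one of them. *Split* means $K^C$-split, and $F\sim F'$ means that $F-F'$ is split.

The sum of an $L$-split and an $L'$-split function is $LL'$-split. Being $L$-split is preserved by multiplication by any integer, and by arbitrary substitutions made in each variable separately.

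A map $\Phi$ from $G^s$ or $\mathbb Z^s$ to $\mathbb T$ is *almost multilinear* if, in each position $i$, the defect
$$\Phi(\dots,x+y,\dots)-\Phi(\dots,x,\dots)-\Phi(\dots,y,\dots)$$
is split. Here the pair $(x,y)$ counts as the $i$th variable. Freezing one argument of $\Phi$ gives a degenerate function. So for each fixed $x$, as functions of $h$,
$$\Phi(x+h)\sim\Phi(h),\qquad \Phi(x-h)\sim(-1)^s\Phi(h).\tag{3}$$

**Lemma 5.** *Let $Q$ be $G^s$, or the integer box $[-H,H]^s$ with $1\le H\le N^2$. Let $\Phi$ be almost multilinear and $\epsilon\ge0$. If $\Phi$ is within $\epsilon$ of a split function on a dense set $E\subset Q$, then the same holds on all of $Q$.*

*Proof.* Since $K\ge\log N$, a collection of $K^C$ random translates of $E$ covers $Q$ with positive probability. Apply (3) on each translate and join the lists. ∎

Next we prove a Balog–Szemerédi–Gowers theorem with metric errors. It is in the spirit of Milićević's abstract version of that theorem; see [M].

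**Lemma 6.** *Let $V$ be an abelian group with a symmetric subadditive function $\|\cdot\|:V\to[0,\infty]$ satisfying $\|0\|=0$. Let $T\subset G$ and $\psi:T\to V$. Suppose that at least $K^{-C}P^3$ quadruples in $T$ satisfy*
$$t_1-t_2=t_3-t_4,\qquad\|\psi(t_1)-\psi(t_2)-\psi(t_3)+\psi(t_4)\|\le r.$$
*Then there is $T'\subset T$, dense in $G$, such that for each $z\in G$ the set*
$$\{\psi(t_1)+\psi(t_2)+\psi(t_3):t_i\in T',\ t_1+t_2+t_3=z\}$$
*is covered by $K^C$ balls of radius $108r$.*

*Proof.* Write $\psi(x,y)=\psi(x)-\psi(y)$. By averaging, choose $w(u)\in V$ for each $u\in G$ so that at least $K^{-C}P^2$ pairs satisfy $\|\psi(x,y)-w(x-y)\|\le r$. These pairs form a dense bipartite graph. By the paths-of-length-three lemma [TV, Corollary 6.20], there are dense $T_1,T_2$ such that every $(x,y)\in T_1\times T_2$ is joined by at least $\epsilon P^2$ paths of length three, where $\epsilon=K^{-C}$.

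These paths give $\epsilon P^2$ distinct triples with
$$u_1-u_2+u_3=x-y,\qquad\|\psi(x,y)-w(u_1)+w(u_2)-w(u_3)\|\le3r.$$
So, for a fixed difference $x-y$, at most $1/\epsilon$ of the values $\psi(x,y)$ can be pairwise more than $6r$ apart. We can therefore colour $T_1\times T_2$ with at most $1/\epsilon$ colours per difference, so that pairs of one colour have the same difference and have $\psi$-values within $12r$.

For a suitable $\epsilon'=K^{-C}$, at least half of the pairs lie in colour classes of size at least $\epsilon'P$. Choose $y_*$ so that the set $T'$ of $x$ with $(x,y_*)$ in such a class is dense.

Let $t_1,t_2,t_3\in T'$ have sum $z$. Choose $(x_i,y_i)$ with the colour of $(t_i,y_*)$, in at least $(\epsilon'P)^3$ ways. Record the colours of $(x_1,y_2)$, $(x_2,y_3)$ and $(x_3,y_1)$. The record and $x_1$ determine the choice, so at least $\epsilon'^3P^2$ records occur.

The three recorded differences sum to $z-3y_*$, so at most $\epsilon^{-3}P^2$ records are possible for this $z$. Also $\sum\psi(x_i,y_{i+1})=\sum\psi(x_i,y_i)$. Hence two triples sharing a record have values of $\sum\psi(t_i)$ within $9\cdot12r$. Any family of such values that are pairwise more than $108r$ apart thus has at most $(\epsilon\epsilon')^{-3}$ members. ∎

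**Proposition 7.** *Let $g:G\to\mathbb C$ satisfy $|g|\le1$. Suppose $|\widehat{\Delta_hg}(\xi(h))|\ge K^{-C}$ for all $h$ in a dense set $E\subset G^s$. Then $\xi$ agrees on a dense subset of $E$ with an almost multilinear map $\Phi:G^s\to\mathbb T$.*

*Proof.* We use induction on $s$. The case $s=0$ is trivial. Write points as $(h,t)$ with $h\in G^{s-1}$. For $t$ in a dense set $T$, the slice of $E$ at $t$ is dense. The inductive hypothesis, applied to $\Delta_tg$, gives an almost multilinear $\Phi_t$ that agrees with $\xi(\cdot,t)$ on a dense subset $E_t$ of that slice.

For a dense set of $h$, the set $\{t\in T:h\in E_t\}$ is dense. Gowers's lemma [G, Proposition 6.1], applied to $\Delta_hg$, says that this set contains $K^{-C}P^3$ quadruples with
$$t_1-t_2=t_3-t_4,\qquad \xi(h,t_1)-\xi(h,t_2)=\xi(h,t_3)-\xi(h,t_4).$$
Now average over $h$. For $K^{-C}P^3$ additive quadruples in $T$, the almost multilinear map $\Phi_{t_1}-\Phi_{t_2}-\Phi_{t_3}+\Phi_{t_4}$ vanishes on a dense set. By Lemma 5 it is split.

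Apply Lemma 6 to $\psi(t)=\Phi_t$. Here $V$ is the group of maps $G^{s-1}\to\mathbb T$, with $\|F\|=\log\inf\{L:F\text{ is }L\text{-split}\}$, and $r=C\log K$. This gives a dense set $T'$.

Choose $X\ni0$ with $|X|\le K^C$ and $T'+X=G$. Choose $\tau:G\to T'$, equal to the identity on $T'$, with $t-\tau(t)\in X$. Define
$$\Phi(h,t)=\Phi_{\tau(t)}(h).$$
This agrees with $\xi$ when $t\in T'$ and $h\in E_t$. Its defects in the first $s-1$ positions are split for each $t$. They are therefore split jointly, by combining the $j$th members of the lists as $t$ varies.

For the last position, write $\Phi(t)=\Phi(\cdot,t)$. The defect equals
$$[\Phi(t+t')+\Phi(0)+\Phi(-t-t')]-[\Phi(t)+\Phi(t')+\Phi(-t-t')]-\Phi(0).$$
In each bracket, the three values of $\tau$ have their sum in $-(X+X+X)$. So by Lemma 6, for each $(t,t')$ the defect is a split function of $h$ plus one of $K^C$ fixed functions of $h$. The fixed functions do not depend on $(t,t')$, so they are degenerate. Hence the defect is split. ∎

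## 4. Rigidity under dilation

Now let $s\ge1$. Say that $F:\mathbb Z^s\to\mathbb T$ is *null at scale $H$* if on $[-H,H]^s$ it is within $K^C/H$ of a split function. For $\mathbf m=(m_0,\dots,m_s)\in\mathbb Z^{s+1}$ and $a\in\mathbb Z$, put
$$(\mathbf m\cdot F)(h)=m_0F(m_1h_1,\dots,m_sh_s),\qquad F_a(h)=aF(ah).$$
These operations preserve almost multilinearity, with the same constants. We use three facts.

* **(N1)** Nullity is preserved by bounded sums and by lowering the scale. For almost multilinear maps, Lemma 5 also allows raising the scale by a factor $K^C$.
* **(N2)** If $F$ is null at scale $H$ and all $|m_i|\le M$, then $\mathbf m\cdot F$ is null at scale $H/M$.
* **(N3)** If $1\le t\le K^C$ and $tF$ is within $\epsilon$ of a split function, then so is $F$. To see this, lift the summands of each degenerate function to $[0,1)$, divide by $t$, and allow the $t$ constants $j/t$.

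**Lemma 8.** *Let $\Psi$ be almost multilinear and $N^{1/4}\le H\le N$. Let $m_1,\dots,m_{s+2}$ be positive integers with pairwise gcds at most $K^C$ and product $M\le H^{1/3}$. If each $\Psi_{m_j}$ is null at scale $H/m_j$, then $\Psi$ is null at scale $H$.*

*Proof.* The integer $q=\gcd_j(M/m_j)$ is at most $K^C$. For each $x\in q\mathbb Z\cap[-H,H]$, fix a decomposition
$$x=\sum_jx^{(j)},\qquad (M/m_j)\mid x^{(j)},\qquad |x^{(j)}|\le2H.$$
One exists by Bézout's identity, after reducing all but one summand modulo $M$. Then
$$\Psi(x_1,\dots,x_s)\sim\sum_{j_1,\dots,j_s}\Psi(x_1^{(j_1)},\dots,x_s^{(j_s)}).$$
By Lemma 5, it suffices to show that each summand $F$ is within $K^C/H$ of a split function on $(q\mathbb Z\cap[-H,H])^s$.

At least two indices are missing from $j_1,\dots,j_s$. The corresponding integers $m,m'$ divide all the arguments of this summand. So $mF$ and $m'F$ are within $K^Cm/H$ and $K^Cm'/H$ of split functions. With $t=\gcd(m,m')$, Bézout's identity gives
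$$tF=S+\epsilon,\qquad S\text{ split},\quad \epsilon\text{ real valued},\quad|\epsilon|\le K^Cmm'/H.$$
Multiplying by $m$ gives $m\epsilon\equiv S'+O(K^Cm/H)\pmod 1$, with $S'$ split.

Lift the summands of the degenerate functions defining $S'$ to $[0,1)$. Since $|m\epsilon|\le1$, the congruence becomes an equality of real numbers after adding one of $O_s(1)$ integers. Dividing by $m$ shows that $\epsilon$ is within $K^C/H$ of a split function. The same then holds for $tF$, and by (N3) for $F$. ∎

**Proposition 9.** *Let $\Phi$ be almost multilinear on $\mathbb Z^s$. Let $K^{C_1}\le A\le N^{3/4}$, with $C_1$ a sufficiently large constant. Suppose there is $\Psi:\mathbb Z^s\to\mathbb T$ such that $\Phi_a-\Psi$ is null at scale $N/A$ for a dense set of $a\in[A]$. Then $\Phi$ is null at scale $N$.*

*Proof.* **An identity for permanents.** Put $d=s+1$ and $r=d(4d)^d$. Take indeterminates $x_{ij}$, for $0\le i\le s$ and $1\le j\le r$. For $S\subset[r]$ of size $d$, let $\mathrm{per}_S$ be the permanent of the submatrix with columns $S$.

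These permanents have no common complex zero with all $x_{ij}\ne0$. To see this, divide the circle into $4d$ equal arcs. By pigeonhole there are $d$ columns such that, in each row, their entries have arguments in a single arc. All terms of the corresponding permanent have arguments in one arc of length $\pi/2$, so their sum is nonzero.

The Nullstellensatz now gives positive integers $n_0,\ell$ and integer polynomials $Q_S$, all depending only on $s$, with
$$n_0\prod_{i,j}x_{ij}^{\ell}=\sum_SQ_S\,\mathrm{per}_S.\tag{4}$$
Taking homogeneous components, we may assume that each $Q_S$ is homogeneous of degree $r\ell-1$ in each row.

Given integers $k_1,\dots,k_r$, let $x_{ij}$ act on functions as the tuple $\mathbf m$ with $k_j$ in position $i$ and 1 elsewhere. These operators are additive and commute. So (4) holds as an identity of operators.

**Descent.** Put $J=12r\ell(s+2)$ and $A_0=A^{1/J}$. We prove the following claim for $1\le j\le J$:

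> If the hypothesis holds with $A_0^j$ in place of $A$, then $\Phi_b$ is null at scale $N/A_0^{j-1}$ for every positive integer $b\le A_0^{j-1}$.

The conclusion gives the hypothesis for $j-1$, with $\Psi=0$. The case $j=1$ is the assertion of the proposition.

Let $\mathcal A\subset[A_0^j]$ be the dense set, put $H=N/A_0^j$, and fix $b$. By averaging, $\mathcal A$ is dense in some progression $a_0+b[A_0]$. Put $n=r(s+2)$. Repeated Cauchy–Schwarz gives at least $K^{-C}A_0^{n+1}$ cubes
$$\Big\{a+b\sum_{i\in I}k_i:I\subset[n]\Big\}\subset\mathcal A\cap(a_0+b[A_0]).$$
For $L\le A_0$, only $O(A_0^{n+1}/L)$ of them have some $|k_i|\le A_0/L$ or some $\gcd(k_i,k_{i'})>L$ with $i\ne i'$. As $C_1$ is large, we can take $L=K^C$ and find a cube with neither defect. Changing the base vertex makes all $k_i$ positive.

Divide the $k_i$ into $s+2$ blocks of size $r$. Consider one block, say $k_1,\dots,k_r$. For $S\subset[r]$ of size $d$,
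$$\sum_{I\subset S}(-1)^{d-|I|}\,\Phi_{a+b\sum_{i\in I}k_i}\ \sim\ \mathrm{per}_S\cdot\Phi_b.$$
Indeed, expand the outer factor and all $s$ arguments additively. The alternating sum retains exactly the terms in which each $k_i$, $i\in S$, occupies one of the $d$ positions.

The left side is null at scale $H$, because $\Psi$ cancels. Put $m=(k_1\cdots k_r)^\ell$. By (4) and (N2), $n_0\Phi_{bm}$ is null at scale $H/A_0^{r\ell-1}$. Since $m\ge K^{-C}A_0^{r\ell}$, (N1) and (N3) show that $(\Phi_b)_m$ is null at scale $HA_0/m$.

The $s+2$ blocks give integers $m$ with pairwise gcds at most $K^C$ and product at most $A^{1/12}\le H^{1/3}$. By Lemma 8, $\Phi_b$ is null at scale $HA_0$. This proves the claim. ∎

## 5. Proof of Theorem 3 and Corollary 4

Dividing by $M$, we may assume $M=1$. We prove, for every $s\ge1$, that
$$\|g\|_{U^{s+2}(G)}\ge K^{-1}\quad\Longrightarrow\quad\|g\|_{U^{s+1}(G)}\ge K^{-C}.\tag{5}$$
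This suffices. Take $K=\log N/\|g\|_{U^s(G)}$. Either $K$ exceeds a fixed small power of $N$, or iterating (5) gives $\|g\|_{U^2(G)}\ge K^{-C}$. In both cases the theorem follows, since $\|g\|_{U^2(G)}^2\ll\|S_g\|_\infty/N$.

**Step 1: correlation with an atom.** We have $\|g\|_{U^{s+2}}^{2^{s+2}}=\mathbb E_{h\in G^s}\|\Delta_hg\|_{U^2}^4$. So $\Delta_hg$ has a Fourier coefficient of size at least $K^{-C}$ for a dense set of $h$. Proposition 7 gives an almost multilinear $\Phi$ and a dense set $E$ on which $\Phi(h)\in P^{-1}\mathbb Z/\mathbb Z$ and
$$|\widehat{\Delta_hg}(\Phi(h))|\ge K^{-C}.\tag{6}$$
Regard $\Phi$ also as a periodic map on $\mathbb Z^s$. For suitable $|c(h)|\le1$ supported on $E$, the function
$$D(x)=\mathbb E_{h\in G^s}\,c(h)e(-\Phi(h)x)\prod_{\sigma\ne0}\mathcal C^{|\sigma|}g(x+\sigma\cdot h)$$
satisfies $|D|\le1$ and $\mathbb E_xg(x)D(x)\ge K^{-C}$. Hence some atom satisfies
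$$\Big|\sum_{ab\in I,\ A/2<a\le A}\alpha(a)\beta(b)D(ab)\Big|\ge K^{-C}N.\tag{7}$$
Put $B=N/A$.

**Step 2: $\Phi$ is null at scale $N$.** First suppose $A\ge K^{C_1}$. Apply Cauchy–Schwarz in $b$ to (7). We obtain an $a'$ and a dense set of $a\in[A]$ such that
$$\Big|\sum_{b\in I_a}D(ab)\overline{D(a'b)}\Big|\ge K^{-C}B,$$
where $I_a\subset[2B]$ is an interval.

Expand the two copies of $D$, with variables $h$ and $h'$. For $u\in[B]^s$, substitute
$$b\mapsto b+\textstyle\sum_iu_i,\qquad h\mapsto h-au,\qquad h'\mapsto h'-a'u.$$
The argument $ab+\sigma\cdot h$ becomes $ab+\sigma\cdot h+a\sum_{i:\sigma_i=0}u_i$. Since $\sigma\neq0$, it is independent of some $u_i$. The same holds for the primed arguments.

Average over $u$, and fix $h,h'$ by pigeonhole. This gives
$$\Big|\sum_b\mathbb E_u\,\tilde c(u)\,1_{I_a}\big(b+\textstyle\sum_i u_i\big)\,e(-\theta(u)b)\prod_{i=1}^sg_i(b,u)\Big|\ge K^{-C}B,$$
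where $|\tilde c|,|g_i|\le1$, each $g_i$ is independent of $u_i$, and
$$\theta(u)=a\Phi(h-au)-a'\Phi(h'-a'u).$$

Only $O(B)$ values of $b$ contribute. Apply (1) for each $b$, and then Hölder's inequality. The resulting sum over $b$ is a geometric series over an intersection of intervals, so
$$\mathbb E_{u^0,u^1}\min\Big(2B,\ \Big\|\sum_\sigma(-1)^{|\sigma|}\theta(u^\sigma)\Big\|_{\mathbb T}^{-1}\Big)\ge K^{-C}B.$$
Fix a suitable $u^1$. Then $\theta$ is within $K^C/B$ of a degenerate function on a dense subset of $[B]^s$.

By (3), $\theta\sim(-1)^s(\Phi_a-\Phi_{a'})$. Lemma 5 shows that $\Phi_a-\Phi_{a'}$ is null at scale $B$. The constants so far do not depend on $C_1$, so Proposition 9 applies, and $\Phi$ is null at scale $N$.

If $A<K^{C_1}$, the atom has type I. Then (7) gives one $a$ with $|\sum_{b\in I_a}D(ab)|\ge K^{-C}B$. The same argument, with the primed factors omitted, shows that $\Phi_a$ is null at scale $B$. Since $a\le K^{C_1}$, (N3) and Lemma 5 again show that $\Phi$ is null at scale $N$.

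**Step 3: lowering the degree.** By (N1) and pigeonhole, $\Phi$ is within $K^C/P$ of a single degenerate function on a dense subset of $E$. Round its summands to multiples of $1/P$, and pigeonhole the remaining error. On a dense subset of $E$ we now have $\Phi=\sum_iF_i$, where $F_i:G^s\to P^{-1}\mathbb Z/\mathbb Z$ is independent of $h_i$. By (6) and (1),
$$K^{-C}\le\mathbb E_{x,t,h}\,\Delta_h(\Delta_tg)(x)\,e\Big(t\sum_iF_i(h)\Big)\le\mathbb E_t\|\Delta_tg\|_{U^s(G)}\le\|g\|_{U^{s+1}(G)}^2.$$
This proves (5) and Theorem 3. ∎

*Proof of Corollary 4.* Let $R=N^\kappa$ with $\kappa>0$ small, and let $g$ be $\mu$ or $\Lambda-\Lambda_R$ on $[N]$. By Vaughan's identities [IK, Chapter 13], $g$ is a combination of atoms with coefficient sum $N^{o(1)}$, apart from a negligible term supported on $[N^{1/3}]$.

If $|\theta-a/q|\le R/N$ for some $q\le R$, the zero-free half-plane [O] and partial summation give $S_g(\theta)\ll R^{O(1)}N^{7/8+o(1)}$. For other $\theta$, the classical minor arc bounds [IK, Chapter 13] give $S_g(\theta)\ll N^{1+o(1)}R^{-1/4}$. Theorem 3 therefore gives $\|g\|_{U^s[N]}\ll N^{-c}$.

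By (2), we may replace $\Lambda$ by $\Lambda_R$ in the count of progressions, with a power-saving error. Counting lattice points in residue classes then gives the truncated singular series, with error $O(R^{O(k)}N)$. The non-constant terms of its Euler factor at $p$ have absolute sum $O_k(p^{-2})$, so the tail is $O(R^{-1/2})$. ∎

## 6. A uniform weight on the primes

To keep Theorem 1 independent of [O], we reweight the primes so as to cancel the effect of zeros near 1.

**Proposition 10.** *For $s\ge2$ there are $c,\kappa_0\in(0,1)$ such that the following holds for each fixed $0<\kappa\le\kappa_0$. For arbitrarily large $N$, with $R=N^\kappa$, there are $f,g:[N]\to\mathbb C$ such that $f$ is supported on primes and*
$$|f|\le2\log N,\qquad |g|\le N^{o(1)},\qquad\|g\|_{U^s[N]}\le R^{-c},\qquad f-g=\Lambda_R\ \text{ on }[N/4].$$

*Proof.* **Step 1: removing short type I sums.** Let $\Lambda'$ be $\Lambda$ restricted to the primes in $[N]$. We claim that
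$$\Lambda'=\Lambda_{\mathrm{II}}+E,\qquad \|E\|_{U^s[N]}+\|S_E\|_\infty/N\ll N^{-c_1},\tag{8}$$
where $c_1=c_1(s)>0$ and $\Lambda_{\mathrm{II}}$ is a combination of type II atoms with coefficient sum $N^{o(1)}$.

Apply Vaughan's identity with both cutoffs equal to $N^{1/3}$. Prime powers, and the term supported on $[N^{1/3}]$, go into $E$. In each atom with $A<N^{1/10}$, replace $\beta\equiv1$ by
$$\tau(b)=\Big(\sum_{Q<p\le2Q}\frac1p\Big)^{-1}\sum_{Q<p\le2Q}1_{p\mid b},\qquad Q=N^{1/5}.$$
Grouping $a$ with $p$ writes the result as a combination of type II atoms.

The function $\tau-1$ is a sum of the phases $e(jb/p)$, $0<j<p$, with coefficients $O(Q^{-1}\log N)$. These frequencies are $(2Q)^{-2}$-separated. So the exponential sum of the atom changes by at most
$$N^{o(1)}\sum_{A/2<a\le A}Q^{-1}(N/a+Q^2)\le N^{4/5+o(1)}.$$
Theorem 3 bounds the $U^s$ norm of the change. This proves (8).

**Step 2: choosing $N$.** Consider the nontrivial zeros $\rho$, with $|\Im\rho|\le T$, of all primitive Dirichlet $L$-functions of conductor at most $T$. We use two classical facts.

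* At most one has $\Re\rho\ge1-2c_2/\log T$, for an absolute $c_2>0$ (Landau–Page).
* The number with $\Re\rho\ge\alpha$ is $O(T^{C_2(1-\alpha)})$, for an absolute $C_2$ (Gallagher [Ga, Theorem 6]).

Call $T$ *good* if none has $\Re\rho>1-c_2/\log T$. There are arbitrarily large good $T$, by a device of Maier: if $\rho$ violates the condition, increase $T$ until $\Re\rho=1-c_2/\log T$, and apply Landau–Page. Choose $N$ so that $T=R^3$ is good.

**Step 3: the weights.** Fix a smooth $w\ge0$ supported in $[-2/3,2/3]$ with $\sum_{m\in\mathbb Z}w(u+m)=1$. Thus $w=1$ on $[-1/3,1/3]$. For $\sqrt N\le M\le N/2$, put $u(x)=\frac1{10}\log(x/M)$. Let $\sigma$ be the measure on the primes with masses
$$\sigma(p)=\frac{w(u(p))\log p}{10p}.$$
Its total mass is $O(1)$. For primitive $\chi$ and $j\in\mathbb Z$, put $\xi_{\chi,j}(n)=\chi(n)e(ju(n))$. If the conductor is at most $R^2$ and $|j|\le2R^2$, the smoothed explicit formula gives
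$$\int\xi_{\chi,j}\,d\sigma=1_{\chi=1,\,j=0}+O\Big(M^{-1/3}+\sum_{\rho}\frac{M^{\Re\rho-1}}{(1+|2\pi j+10\Im\rho|)^{10}}\Big).$$
Here $\rho$ runs over the nontrivial zeros of $L(\cdot,\chi)$. By Step 2, the errors summed over all these $(\chi,j)$ are
$$\ll R^6M^{-1/3}+R^6T^{-8}+e^{-c_2/(12\kappa)}.$$
The middle term accounts for $|\Im\rho|>T$. The total is at most $1/2$ if $\kappa_0$ is small and $N$ is large.

Let $\Xi$ be the set of $\xi_{\chi,j}$ with conductor at most $R$ and $|j|\le R^2$. The primes in the support of $\sigma$ exceed $R^2$. So the matrix $(\int\xi\bar\xi'\,d\sigma)_{\xi,\xi'\in\Xi}$ differs from the identity by a matrix whose absolute row and column sums are at most $1/2$. A Neumann series gives
$$W_M=\sum_{\xi\in\Xi}a_\xi\xi,\qquad\sum|a_\xi|\le2,\qquad\int W_M\,\xi\,d\sigma=1_{\xi=1}\quad(\xi\in\Xi).\tag{9}$$

**Step 4: uniformity.** Fix a smooth $\psi\ge0$ supported in $[1/2,2]$ with $\sum_{j\ge0}\psi(x/2^j)=1$ for $x\ge1$. Write $\psi_M(x)=\psi(x/M)$, and set $W_M=0$ for $M<\sqrt N$. Summing over powers of two $M\le N/2$, put
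$$f=\sum_M\psi_MW_M\Lambda',\qquad g=\sum_Mg_M,\qquad g_M=\psi_M(W_M\Lambda'-\Lambda_R).$$
Only the Gowers norm bound remains to be checked. The terms with $M<\sqrt N$ are negligible by their support, so let $M\ge\sqrt N$.

The function $\psi_MW_M$ is a superposition of linear phases of total mass $O(R^5)$. By (8), for small $\kappa_0$ we may replace $g_M$ by
$$g_M^*=\psi_M(W_M\Lambda_{\mathrm{II}}-\Lambda_R).$$
This costs $O(1/R)$ in the Gowers norm and $O(N/R)$ in the exponential sum. Each $\xi$ is a unimodular constant times a completely multiplicative function, and $\psi_M$ has bounded variation. So $g_M^*$ is a combination of atoms with coefficient sum $N^{o(1)}$. By Theorem 3 it suffices to prove
$$\|S_{g_M^*}\|_\infty\le N^{1+o(1)}R^{-1/2}.\tag{10}$$

First suppose $\theta=a/q+t$ with $(a,q)=1$, $q\le R$ and $|t|\le R/M$. Put $h(u)=10x\psi_M(x)e(tx)$, where $x=Me^{10u}$. This function is supported in $|u|\le0.07$, so it equals its 1-periodisation on the support of $w$. The Fourier coefficients of the periodisation with $|j|>R^2$ have absolute sum $O(M/R)$. Expand $e(ap/q)$ in characters modulo $q$, and use (9):
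$$S_{\psi_MW_M\Lambda'}(\theta)=\int W_M(p)e(ap/q)h(u(p))\,d\sigma(p)=\frac{\mu(q)}{\varphi(q)}\int\psi_M(x)e(tx)\,dx+O(M/R).$$
Poisson summation gives the same formula for $S_{\psi_M\Lambda_R}(\theta)$. So (10) holds at such $\theta$.

For all other $\theta$, Poisson summation gives $S_{\psi_M\Lambda_R}(\theta)\ll M/R$. Dirichlet's theorem gives a reduced fraction with $|\theta-a/q|\le q^{-2}$ and $R<q\le M/R$. Vinogradov's bilinear estimate [IK, Chapter 13] bounds the exponential sum of a type II atom by
$$N^{1+o(1)}\big(1/q+q/N+N^{-1/10}\big)^{1/2}.$$
This proves (10). ∎

## 7. Proof of Theorem 1

We quote three results.

* **Strong approximation** [W]. A finitely generated Zariski dense subgroup of $\mathrm{SL}_2(\mathbb Z)$ has open closure in $\mathrm{SL}_2(\hat{\mathbb Z})$.
* **Expansion** [BGS, Theorem 1.2]. The Cayley graphs of its reductions modulo squarefree integers, for a fixed finite symmetric generating set, form an expander family.
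* **Lattice point counting** [NS, §3]. There is an absolute $C_0\ge1$ such that, for $T\ge q^{C_0}$, each residue class modulo $q$ contains $O(T^2/q^3)$ elements of $\mathrm{SL}_2(\mathbb Z)$ of norm at most $T$.

Take $c,\kappa_0$ from Proposition 10 with $s=2k+1$. Put
$$\kappa=\min\Big(\kappa_0,\frac1{50kC_0}\Big),\qquad\eta_0=\min\Big(\frac{\kappa c}{24},\frac1{10C_0}\Big),\qquad\delta_k=1-\frac{\eta_0}2.$$
Fix $\eta\in(2-2\delta,\eta_0)$ and $\varepsilon\in(0,\eta_0)$. Implied constants may now depend on all the fixed data.

### A random point of the orbit

The image of $\Gamma$ modulo $q$ is a finite group. Multiplying by fixed representatives of its elements shows that $\{\gamma\in\Gamma:\gamma\equiv I\bmod q\}$ also has exponent $\delta$.

When $3\mid q$, this set lies in a free group. Cyclic groups have only $O(T)$ elements of norm at most $T$, so the set contains two non-commuting elements. They generate a Zariski dense subgroup. The closure of $\Gamma$ in $\mathrm{SL}_2(\hat{\mathbb Z})$ is a compact subsemigroup, hence a group, and it is therefore open.

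Let $D$ be a common denominator of the coefficients of the $L_i$. Choose $q_0$ divisible by $3D^2$ so that:

* the closure of $\Gamma$ contains the kernel $\mathcal K$ of reduction modulo $q_0$;
* each prime $p\nmid q_0$ exceeds $2k$, and the linear parts of the $L_i$ are nonzero and pairwise independent modulo $p$.

Put $\Gamma_0=\Gamma\cap\mathcal K$ and $\Omega(T)=\{\gamma\in\Gamma_0:\|\gamma\|\le T\}$. Then $|\Omega(T)|\ge T^{2-\eta}$ for large $T$. Choose $v_1\in\mathcal O$ with $\prod L_i(v_1)$ coprime to $q_0$. The product remains coprime to $q_0$ on $v_1\Gamma_0$.

The semigroup $\Gamma_0$ is dense in $\mathcal K$. By strong approximation, some finite $S\subset\Gamma_0$ generates a dense subgroup of $\mathcal K$. Let $\gamma_0$ be a product of $\asymp\log N$ independent uniform elements of $S\cup\{I\}$, with the length chosen so that $\|\gamma_0\|\le N^\varepsilon$.

Apply expansion to one step of this walk composed with its adjoint. We obtain $\varepsilon_1>0$ such that
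$$\|\mathbb E\,\pi(\gamma_0)\|\le N^{-\varepsilon_1}\tag{11}$$
for all nontrivial irreducible unitary representations $\pi$ of $\mathrm{SL}_2(\mathbb Z/r\mathbb Z)$, with $r$ squarefree and coprime to $q_0$.

Take $N,R,f,g$ from Proposition 10, and put
$$Y=R^{c/3},\qquad X=N^{1-2\varepsilon}/Y.$$
Fix $j_0$ with $2^{-j_0}\le\varepsilon_1/6$. Define $Z_j=Z^{2^{-j}}$, where $Z$ is determined by $\prod_{j=0}^{j_0}Z_j^{16}=X$. Then $Z\ge X^{1/32}\ge R^{kC_0}$.

Let $\gamma$ be $\gamma_0$ followed by 16 uniform elements of $\Omega(Z_j)$ for each $0\le j\le j_0$. Let $\omega$ be uniform in $\Omega(Y)$. All choices are independent. Put
$$v=v_1\gamma,\qquad w=v\omega\in\mathcal O.$$
Then $|v|\le V:=|v_1|N^{1-\varepsilon}/Y$. For large $N$ we have $|w|\le N$ and $|L_i(w)|\le N/4$.

**Lemma 11.** *The laws $\nu_v,\nu_w$ of $v,w$ satisfy*
$$\|\nu_v\|_{\ell^2}\le X^{-1+\eta}N^{o(1)},\qquad\|\nu_w\|_{\ell^2}\le(XY)^{-1+\eta}N^{o(1)}.$$

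*Proof.* This is the usual Kunze–Stein estimate. Thicken the lattice points in $\mathrm{SL}_2(\mathbb R)$, and use Cartan coordinates. For $x\ne0$ and $T\ge2$, this gives
$$\sum_{\substack{\gamma'\in \mathrm{SL}_2(\mathbb Z)\\\|\gamma'\|\le T}}\frac{|x|}{|x\gamma'|}\ll\int_1^{2T}\int_0^{2\pi}\frac{t\,d\theta\,dt}{(t^2\cos^2\theta+t^{-2}\sin^2\theta)^{1/2}}\ll T\log T.$$
The ball is closed under inversion. By Schur's test with weight $|x|^{-1}$, the sum of its elements acts on $\ell^2(\mathbb Z^2\setminus\{0\})$ with norm $O(T\log T)$. By positivity, averaging over $\Omega(T)$ has norm $O(T^{-1+\eta}\log T)$. Apply this to each of the boundedly many factors after $\gamma_0$. ∎

### The main term

**Lemma 12.** *We have $\mathbb E\prod_i\Lambda_R(L_i(w))=\mathfrak S+o(1)$ for a constant $\mathfrak S>0$.*

*Proof.* Let $1<r\le R^k$ be squarefree and coprime to $q_0$. Let $\pi$ be an irreducible representation of $\mathrm{SL}_2(\mathbb Z/r\mathbb Z)$ that is nontrivial at each prime factor of $r$. We claim that
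$$\|\mathbb E\,\pi(\gamma\omega)\|\le r^{-3}N^{-\varepsilon_1/6}.\tag{12}$$
For $r\le N^{\varepsilon_1/6}$ this follows from (11).

For larger $r$ we use the multiplicity argument of Sarnak–Xue and Gamburd. Choose $j$ with $r^{C_0}\le Z_j\le r^{2C_0}$. A uniform $\gamma'\in\Omega(Z_j)$ lies in any given class modulo $r$ with probability $O(Z_j^\eta/r^3)$. Also $\dim\pi\ge\prod_{p\mid r}\frac{p-1}2\gg r^{0.9}$. Plancherel's formula gives
$$\|\mathbb E\,\pi(\gamma')\|^2\ll Z_j^\eta/\dim\pi\ll r^{-0.7}.$$
The sixteen factors at this scale together contribute at most $r^{-4}$. This proves (12).

Now expand $\prod_i\Lambda_R(L_i(w))$ as a sum over $d_1,\dots,d_k$, and put $d=[d_1,\dots,d_k]$. Only terms with $(d,q_0)=1$ occur. As a function of $\gamma\omega$, the indicator of the conditions $d_i\mid L_i(w)$ is a product $\prod_{p\mid d}F_p$. Here $F_p$ is an indicator function on $\mathrm{SL}_2(\mathbb F_p)$ with mean $m_p\le2/p$. Write
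$$\prod_{p\mid d}F_p=\sum_{r\mid d}\ \prod_{p\mid d/r}m_p\prod_{p\mid r}(F_p-m_p).$$
For $r>1$, the last product is bounded by 1 and involves only representations covered by (12). The group has order at most $r^3$, so the expectation of this product is at most $r^{3/2}\cdot r^{-3}N^{-\varepsilon_1/6}$ in absolute value.

The terms with $r>1$ therefore contribute at most $N^{-\varepsilon_1/6+o(1)}/d$ for each tuple $(d_i)$. Each $d$ arises from $N^{o(1)}$ tuples, so their total is $o(1)$.

We may thus replace $\gamma\omega$ by a Haar random element of $\mathcal K$. For $p\nmid q_0$, the reductions of $w$ are then independent and uniform on $\mathbb F_p^2\setminus\{0\}$. Expand in Ramanujan sums. Pairwise independence of the linear parts gives
$$(p-1)^{-|I|}\,\mathbb E\prod_{i\in I}c_p(L_i(w))\ll_kp^{-2}\qquad(\emptyset\ne I\subset[k]).$$
So the series converges absolutely as $R\to\infty$. Its limit is
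$$\mathfrak S=\prod_p\Big(\frac p{p-1}\Big)^k\,\mathbb P\Big(p\nmid\prod_iL_i(w)\Big).$$
The probability is 1 for $p\mid q_0$, and at least $1-2k/p>0$ otherwise. Hence $\mathfrak S>0$. ∎

### Dispersion

Extend $f$ and $g$ to even functions on $\mathbb Q$, vanishing outside $\pm[N]$.

**Lemma 13.** *Let $H(x)=\prod_{i=1}^kF_i(L_i(x))$, where each $F_i$ is $f$ or $g$, and $F_{i_0}=g$ for some $i_0$. Then $\mathbb E\,H(w)=o(1)$.*

*Proof.* As in [BK15], apply Cauchy–Schwarz in the long variable and discard the condition that it lies in the orbit:
$$|\mathbb E\,H(v\omega)|^2\le\|\nu_v\|_{\ell^2}^2\ \mathbb E_{\omega,\omega'}\sum_{x\in\mathbb Z^2\cap[-V,V]^2}H(x\omega)\overline{H(x\omega')}.\tag{13}$$

Let the column vector $e_i$ be the linear part of $L_i$. Call $(\omega,\omega')$ *bad* if $\omega e_{i_0}$ is parallel to a coordinate vector or to some $\omega'e_j$.

The matrices in $\mathrm{SL}_2(\mathbb Z)$ taking one given rational line to another lie in two arithmetic progressions of integer matrices. Only $O(Y)$ of them have norm at most $Y$. So a pair is bad with probability $O(Y^{-1+\eta})$. For a bad pair, we bound the inner sum in (13) trivially by $N^{2+o(1)}Y^{-2}$.

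For any other pair, take a prime $P\in[10DN,20DN]$. Apply (2) to the $2k+2$ integral affine forms
$$DL_i(x\omega),\qquad DL_i(x\omega'),\qquad x_1,\qquad x_2.$$
The corresponding functions are $F_i(\cdot/D)$, their conjugates, and two copies of $1_{[-V,V]}$. There is no wraparound modulo $P$.

The determinants of the linear part of $DL_{i_0}(x\omega)$ with the other linear parts are nonzero and $O(Y^2)$. Hence they are nonzero modulo $P$. So the inner sum is at most
$$N^{2+o(1)}\|g\|_{U^{2k+1}[N]}\le N^{2+o(1)}Y^{-3}.$$

Combining these bounds with Lemma 11 gives
$$|\mathbb E\,H(w)|\le N^{1+o(1)}X^{-1+\eta}Y^{(-3+\eta)/2}\le N^{2\varepsilon+\eta+o(1)}Y^{-1/2}.$$
This tends to zero, since $2\varepsilon+\eta\le\kappa c/8$ and $Y^{1/2}=N^{\kappa c/6}$. ∎

### Conclusion

A line contains $O(N)$ lattice points of norm at most $N$. By Lemma 11 and Cauchy–Schwarz, some $L_i(w)$ vanishes with probability at most $N^{-1/3}$. This event contributes at most $R^kN^{-1/3}=o(1)$ in Lemma 12.

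Outside this event, $\Lambda_R(L_i(w))=(f-g)(L_i(w))$ for every $i$. Lemmas 12 and 13 therefore give
$$\mathbb E\prod_{i=1}^kf(L_i(w))=\mathfrak S+o(1).$$
So all $|L_i(w)|$ are prime with probability $\gg(\log N)^{-k}$. By Cauchy–Schwarz and Lemma 11, the number of distinct such $w$ is
$$\gg(\log N)^{-2k}\|\nu_w\|_{\ell^2}^{-2}\ge N^{(1-2\varepsilon)(2-2\eta)-o(1)}.$$
Taking $\eta$ close to $2-2\delta$ and $\varepsilon$ small gives the stated count.

A fixed plane curve contains $O(N)$ lattice points of norm at most $N$, and $4\delta-2>1$. So the prime points are Zariski dense. ∎

## 8. Proof of Corollary 2

**(a)** Write $F=\frac ab M_1\cdots M_k$, where the $M_i$ have integer coefficients, $b\ge1$ and $(a,b)=1$. Primitivity forces $a=\pm1$.

The orbit $\mathcal O$ is a finite union of orbits of $\Gamma'=\{\gamma\in\Gamma:\gamma\equiv I\bmod b\}$. The polynomial $F$ is primitive on one of these. Otherwise, the product of their obstructing moduli would obstruct $\mathcal O$.

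On that orbit, $b_i=\gcd(M_i(v),b)$ is constant. Choosing $v$ with $(F(v),b)=1$ shows that $\prod b_i=b$. Theorem 1, applied to $\Gamma'$ and $L_i=M_i/b_i$, shows that the saturation number is at most $k$.

Conversely, if every $|M_i(v)|>b$, then $F(v)$ has at least $k$ prime factors. The remaining $v$ lie on finitely many lines. So the saturation number is exactly $k$.

For the area, take $F=\frac16cd(d-c)(d+c)$. It is primitive on the orbit of $(c,d)=(1,2)$, which gives the triple $(3,4,5)$, because $F(1,2)=1$.

**(b)** Let $\Gamma_A$ consist of the products of an even number of matrices $m_a=\begin{pmatrix}0&1\\1&a\end{pmatrix}$ with $1\le a\le A$. If $(c,d)\in(0,1)\Gamma_A$, then $c/d$ has a continued fraction expansion with partial quotients at most $A$. By Hensley's theorems (see [BK14]), $\delta(\Gamma_A)\to1$ as $A\to\infty$.

For $A\ge2$, the group generated by $\Gamma_A$ contains $m_1^{-1}m_2$ and $m_2m_1^{-1}$, which are the two elementary generators of $\mathrm{SL}_2(\mathbb Z)$. So $\Gamma_A$ surjects onto every $\mathrm{SL}_2(\mathbb Z/q\mathbb Z)$, and $cd$ is primitive on the orbit. Choose $A$ with $\delta(\Gamma_A)>\delta_2$, and apply Theorem 1 to the two coordinate forms. ∎
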